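\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}

\title[Von Neumann's inequality and Henkin measures]{Von Neumann's inequality and Henkin measures for the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Von Neumann's inequality, commuting contractions, Schur--Agler class, Landau constants, Henkin measure}
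\subjclass[2020]{Primary 47A13; Secondary 47A30, 47A60, 46E22}

\begin{document}

\begin{abstract}
  We show that there is no constant with which von Neumann's inequality holds for all
  triples of commuting contractions. This answers a question from the 1970s.
  For polynomials in $d \ge 3$ variables with prescribed degrees in $d-2$ of the variables,
  we determine the best constant exactly. We also construct probability measures on the
  $d$-torus that are Henkin for the Schur--Agler norm and have totally null support.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bD$ be the open unit disc and let $\bT$ be the unit circle. A polynomial $p$ in $d$
variables has two natural norms. One is the supremum norm $\|p\|_\infty$ on $\bD^d$.
The other is the \emph{Schur--Agler norm}
\begin{equation*}
  \|p\|_{\SA} = \sup_T \|p(T)\|,
\end{equation*}
where $T=(T_1,\ldots,T_d)$ ranges over all tuples of commuting contractions on Hilbert space.
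Scalar tuples show that $\|p\|_\infty \le \|p\|_{\SA}$. In one and two variables, the reverse
inequality is a cornerstone of operator theory \cite{vN51,Ando63}.

\begin{thm}[von Neumann, And\^o]
  \label{thm:ando}
  If $d \le 2$, then $\|p\|_{\SA} = \|p\|_\infty$ for all polynomials $p$.
\end{thm}

Examples of Kaijser and Varopoulos \cite{Varopoulos74} and of Crabb and Davie \cite{CD75}
show that equality fails for $d \ge 3$. This left the question of whether there is a finite
constant $C(d)$ such that
\begin{equation}
  \label{eqn:question}
  \|p\|_{\SA} \le C(d) \|p\|_\infty
\end{equation}
for all polynomials in $d$ variables. The best constant tends to infinity with $d$
\cite{Varopoulos74,Dixon76}, but as far as we know, its finiteness has not been decided for any
fixed $d \ge 3$. The problem is discussed in \cite[Chapter 1]{Pisier01},
\cite[Chapter 5]{Paulsen02} and \cite{Hartz25}. It has a function theoretic side as well.
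The \emph{Schur--Agler class} consists of the holomorphic functions $f$ on $\bD^d$
with $\|f(rT)\| \le 1$ for all $T$ as above and all $0 \le r < 1$. It is the class for which
transfer function realizations and a Pick theorem are available \cite{Agler90,AM02}, and
\eqref{eqn:question} holds if and only if it contains a non-zero multiple of every bounded
holomorphic function. The strongest positive results known to us are those of \cite{Hartz25}.

\begin{thm}[Hartz]
  \label{thm:hartz}
  If $d=3$, then \eqref{eqn:question} holds with a finite constant for all homogeneous polynomials.
  If $d \ge 3$, then $\|p\|_{\SA} \le c_d (\log(n+2))^{d-2} \|p\|_\infty$ for all polynomials
  of degree at most $n$, where $c_d$ depends only on $d$.
\end{thm}

Our first result is that \eqref{eqn:question} is false for $d=3$, and therefore for all $d \ge 3$.

\begin{thm}
  \label{thm:main}
  Let $L \ge 1$ be an integer, put $N_l = 2^{L-l}$, and let
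  \begin{equation*}
    f_L(z) = \sum_{l=1}^L \frac{(z_1^{N_l} - z_2^{N_l})^2}{N_l (z_1 - z_2)} \, z_3^{2^l-1},
  \end{equation*}
  which is a polynomial of degree $2^L$. Then $\|f_L\|_\infty \le 8$, and there is a triple $T$ of
  commuting contractive matrices with $\|f_L(T)\| \ge \sqrt{L}/2$.
\end{thm}

\begin{cor}
  \label{cor:main}
  The following statements hold.
  \begin{enumerate}[label=\normalfont{(\alph*)}]
    \item There is a triple $T$ of commuting contractions such that
      $\sup \{ \|p(T)\| : \|p\|_\infty \le 1\} = \infty$.
    \item There is a function in the polydisc algebra $A(\bD^3)$ that has no non-zero multiple in the
      Schur--Agler class.
    \item If $d=4$, then \eqref{eqn:question} fails even for homogeneous polynomials.
  \end{enumerate}
\end{cor}

The same construction gives an exact result. \emph{Landau's constants} are
\begin{equation*}
  G_n = \sum_{k=0}^n \frac{1}{16^k} \binom{2k}{k}^2 .
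\end{equation*}
Landau \cite{Landau13} showed that $G_n$ is the largest modulus of a sum $a_0 + \cdots + a_n$ of
Taylor coefficients of a holomorphic function bounded by $1$ on $\bD$. By Stirling's formula,
$G_n \sim \pi^{-1} \log n$.

\begin{thm}
  \label{thm:exact}
  Let $d \ge 3$ and let $n_3,\ldots,n_d \ge 0$ be integers. The smallest constant $C$ such that
  $\|p\|_{\SA} \le C \|p\|_\infty$ for all polynomials $p$ that have degree at most $n_j$ in $z_j$
  for $3 \le j \le d$ is
  \begin{equation*}
    C = G_{n_3} G_{n_4} \cdots G_{n_d}.
  \end{equation*}
\end{thm}

No restriction is placed on the degrees in $z_1$ and $z_2$. For example, the best constant for
polynomials in three variables that are affine in $z_3$ is $5/4$.

Finally, we turn to Henkin measures. For commuting row contractions, the counterpart of the
Schur--Agler norm is the multiplier norm of the Drury--Arveson space \cite{Drury78}, which is not
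equivalent to the supremum norm on the ball. Clou\^atre and Davidson \cite{CD16} conjectured that the
two norms nevertheless have the same Henkin measures. Hartz \cite{Hartz18} disproved this by
means of a measure with totally null support, and Chalmoukis and Hartz \cite{CH24} later described these
Henkin measures in terms of energy. We prove the analogue of the theorem of \cite{Hartz18} for
commuting contractions.

Call a complex Borel measure $\mu$ on $\bT^d$ \emph{Henkin} if $\int p_j \, d\mu \to 0$ for every
sequence of polynomials with $\sup_j \|p_j\|_\infty < \infty$ that tends to $0$ pointwise on $\bD^d$.
Call it \emph{$\SA$-Henkin} if this is only required when $\sup_j \|p_j\|_{\SA} < \infty$.
The two notions coincide for $d \le 2$ by Theorem \ref{thm:ando}.
A \emph{representing measure} is a probability measure $\tau$ on $\bT^d$ with $\int p \, d\tau = p(0)$
for all polynomials $p$. A Borel set is \emph{totally null} if all representing measures vanish on it.

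\begin{thm}
  \label{thm:henkin}
  For each $d \ge 3$, there is a probability measure on $\bT^d$ that is $\SA$-Henkin,
  is not Henkin, and has totally null support.
\end{thm}

Our matrices are of Foguel--Hankel type, a form familiar from work on power bounded and polynomially bounded
operators \cite{Foguel64,Peller82,Pisier97}. The closest earlier work is \cite{Hartz25}.
It treats polynomials in one contraction whose coefficients are arbitrary operators commuting with that
contraction. It relates the best constant to an extremal problem in $H^1$, and uses Foguel--Hankel operators to show
that a logarithmic loss occurs. The upper bound in Theorem \ref{thm:exact} is obtained by that
method. The new point here is that the full loss already occurs when the coefficients are polynomials in two
commuting contractions. This is possible because a bounded function on the bidisc can vanish on the
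diagonal and have a large transversal derivative there at every scale.

Section \ref{sec:prelim} collects three elementary lemmas. In Section \ref{sec:d3}, we build the matrices
and prove Theorem \ref{thm:main} and Corollary \ref{cor:main}. Theorem \ref{thm:exact} is proved in Section
\ref{sec:exact}, and Theorem \ref{thm:henkin} in Section \ref{sec:henkin}.

\section{Preliminaries}
\label{sec:prelim}

We write $\bN = \{0,1,2,\ldots\}$ and order $\bN^m$ coordinatewise. The coefficient of $z^\alpha$ in a polynomial $p$
is $\widehat p(\alpha)$, and $\widehat p(\alpha) = 0$ if $\alpha$ has a negative entry. Normalized Lebesgue
measure on a torus of any dimension is denoted by $\sigma$.

\subsection{The Schur--Agler norm}

Let $m = d-2 \ge 1$. We write the variables as $(z_1,z_2,w)$, where $w = (z_3,\ldots,z_d) \in \bC^m$.
The derivative of a polynomial $p$ transversal to the diagonal is the polynomial
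\begin{equation*}
  (\delta p)(\zeta,w) = \Big( \frac{\partial p}{\partial z_1} - \frac{\partial p}{\partial z_2} \Big)(\zeta,\zeta,w)
\end{equation*}
in $m+1$ variables. The following lemma produces tuples that detect $\delta p$. Its first assertion rests on the
standard criterion for a triangular block matrix to be a contraction.

\begin{lem}
  \label{lem:block}
  Let $Z,W_1,\ldots,W_m$ be commuting contractions on a Hilbert space $\cH$. Let $X$ be an operator on $\cH$ such that
  $XZ = Z^*X$, $XW_i = W_i^*X$ for all $i$, and
  \begin{equation}
    \label{eqn:defect}
    |\langle Xx,y \rangle|^2 \le (\|x\|^2 - \|Zx\|^2)(\|y\|^2 - \|Zy\|^2) \quad (x,y \in \cH).
  \end{equation}
  Then
  \begin{equation*}
    T_1 = \begin{bmatrix} Z^* & X \\ 0 & Z \end{bmatrix}, \quad
    T_2 = \begin{bmatrix} Z^* & -X \\ 0 & Z \end{bmatrix}, \quad
    T_{2+i} = \begin{bmatrix} W_i^* & 0 \\ 0 & W_i \end{bmatrix} \quad (1 \le i \le m)
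  \end{equation*}
  are commuting contractions on $\cH \oplus \cH$. For every polynomial $p$, the upper right entry of $p(T)$
  is $X \, (\delta p)(Z,W)$.
\end{lem}

\begin{proof}
  For $x,x',y,y' \in \cH$, we have
  \begin{equation*}
    \langle T_1 (x',x), (y,y') \rangle = \langle x', Zy \rangle + \langle Xx,y \rangle + \langle Zx,y' \rangle.
  \end{equation*}
  By \eqref{eqn:defect} and the Cauchy--Schwarz inequality in $\mathbb{R}^3$, the modulus of the right-hand side is at most
  $(\|x'\|^2 + \|x\|^2)^{1/2} (\|y\|^2 + \|y'\|^2)^{1/2}$. Thus $T_1$ is a contraction, and the same
  argument applies to $T_2$. The remaining operators are clearly contractions.

  Write $T_1 = Y + E$ and $T_2 = Y - E$, where $Y = Z^* \oplus Z$ and $E$ has the single non-zero entry $X$.
  Our assumptions say that $Y,E,T_3,\ldots,T_d$ commute, so $T$ is a commuting tuple. Since $E^2 = 0$, Taylor's formula gives
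  \begin{equation*}
    p(T) = p(Y,Y,T_3,\ldots,T_d) + E \, (\delta p)(Y,T_3,\ldots,T_d).
  \end{equation*}
  The first summand is block diagonal, and the upper right entry of the second is $X \, (\delta p)(Z,W)$.
\end{proof}

The next lemma is needed only for Theorem \ref{thm:henkin}. Its proof uses the usual way of taking roots of
operators by means of cyclic shifts.

\begin{lem}
  \label{lem:roots}
  Let $n \ge 1$ and let $\beta \in \bZ^d$ satisfy $|\beta_i| < n$ for all $i$. For a polynomial $p$, let
  $q(z) = \sum_{\alpha \in \bN^d} \widehat p(n\alpha - \beta) z^\alpha$. Then $\|q\|_{\SA} \le \|p\|_{\SA}$.
\end{lem}

\begin{proof}
  Let $T$ be a tuple of commuting contractions on $\cH$ and let $\Gamma = \{0,\ldots,n-1\}^d$.
  Define $S_i$ on $\cH \otimes \ell^2(\Gamma)$ as follows. On $x \otimes e_\gamma$, it increases $\gamma_i$ by one
  modulo $n$, and if $\gamma_i = n-1$, it also applies $T_i$ to $x$. The $S_i$ are commuting contractions, and
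  \begin{equation*}
    S^\nu (x \otimes e_\gamma) = T^\alpha x \otimes e_{\gamma'}
    \quad \text{ if } \gamma + \nu = n \alpha + \gamma' \text{ with } \gamma' \in \Gamma.
  \end{equation*}
  Choose $\gamma,\gamma' \in \Gamma$ with $\gamma - \gamma' = \beta$. Then $q(T)$ is the $(\gamma',\gamma)$ entry of $p(S)$.
\end{proof}

\subsection{Landau's constants}

Let $u_k = 4^{-k} \binom{2k}{k}$, so that $G_n = \sum_{k=0}^n u_k^2$. The sequence $(u_k)$ is positive and decreasing, and
$u_0=1$. Its generating function is $(1-z)^{-1/2}$, hence
\begin{equation}
  \label{eqn:convolution}
  \sum_{k=0}^N u_k u_{N-k} = 1 \quad (N \in \bN).
\end{equation}
The numbers in the following lemma are, in reverse order, the first Taylor coefficients of Landau's extremal function.

\begin{lem}
  \label{lem:landau}
  For each $n \in \bN$, there are $\kappa_0,\ldots,\kappa_n \ge 0$ such that
  \begin{equation*}
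    \sum_{N=0}^n \kappa_N = G_n \quad \text{ and } \quad
    \sum_{N=k}^n \kappa_N u_{N-k} = u_k \quad (0 \le k \le n).
  \end{equation*}
\end{lem}

\begin{proof}
  Put $v_j = u_j - u_{j+1}$ for $j<n$ and $v_n = u_n$. Let $\kappa_N = \sum_{j=N}^n v_j u_{j-N} \ge 0$.
  By \eqref{eqn:convolution},
  \begin{equation*}
    \sum_{N=k}^n \kappa_N u_{N-k} = \sum_{j=k}^n v_j \sum_{N=k}^j u_{j-N} u_{N-k} = \sum_{j=k}^n v_j = u_k.
  \end{equation*}
  Multiplying by $u_k$, summing over $k$ and using \eqref{eqn:convolution} again gives $\sum_N \kappa_N = G_n$.
\end{proof}

\section{The case \texorpdfstring{$d=3$}{d=3}}
\label{sec:d3}

In this section, we prove Theorem \ref{thm:main}. The construction of the matrices is no harder for general
$d = m+2$, and we will need it in that generality in Section \ref{sec:exact}.

For an integer $D \ge 1$ and $M \in \bN^m$, define a functional on polynomials by
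\begin{equation*}
  \phi_{D,M}(p) = \frac{1}{D} \, \widehat{\delta p}(D-1,M) = \sum_{i+j=D} \frac{i-j}{D} \, \widehat p(i,j,M).
\end{equation*}
The idea is to compare the two norms on a sum of $L$ such functionals. If the degrees $D$ are lacunary,
then a single bounded polynomial makes all the summands large. On the other hand, if $M$ increases as $D$ decreases,
then the summands can be realized on one weighted space of polynomials at a total cost much smaller than $L$.
The following proposition makes the second statement precise.

\begin{prop}
  \label{prop:matrices}
  Let $D_1 \ge \cdots \ge D_L \ge 1$ be integers, let $M_1,\ldots,M_L \in \bN^m$ and let $c_1,\ldots,c_L \ge 0$.
  Suppose that $q_1,\ldots,q_L : \bN^m \to [0,\infty)$ are finitely supported functions such that
  \begin{enumerate}[label=\normalfont{(\roman*)}]
    \item for $1 \le j \le L$, the function $Q_j = q_1 + \cdots + q_j$ is non-increasing in each coordinate, and
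    \item $c_l^2 \le q_l(k) \, q_l(M_l - k)$ whenever $1 \le l \le L$ and $0 \le k \le M_l$.
  \end{enumerate}
  Then there is a tuple $T$ of $m+2$ commuting contractive matrices such that
  \begin{equation*}
    \Big| \sum_{l=1}^L c_l \, \phi_{D_l,M_l}(p) \Big| \le Q_L(0) \, \|p(T)\|
  \end{equation*}
  for all polynomials $p$.
\end{prop}

\begin{proof}
  For $a \in \bN$ and $k \in \bN^m$, let
  \begin{equation*}
    t_l(a) = \max \Big( 1 - \frac{a}{D_l}, 0 \Big) \quad \text{ and } \quad
    \omega(a,k) = \sum_{l=1}^L t_l(a) \, q_l(k).
  \end{equation*}
  The weight $\omega$ is finitely supported and non-increasing in $a$. Since the $D_l$ are non-increasing,
  $t_1(a) \ge \cdots \ge t_L(a)$. With $t_{L+1} = 0$, summation by parts gives
  \begin{equation*}
    \omega(a,k) = \sum_{j=1}^L \big( t_j(a) - t_{j+1}(a) \big) Q_j(k).
  \end{equation*}
  By (i), $\omega$ is therefore non-increasing in each coordinate of $k$ as well.

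  Equip the polynomials in $(\zeta,w)$ with the seminorm
  \begin{equation*}
    \|x\|^2 = \sum_{a,k} \omega(a,k) \, |\widehat x(a,k)|^2,
  \end{equation*}
  and let $\cH$ be the quotient by the null vectors. This is a finite-dimensional Hilbert space, and
  $\|1\|^2 = Q_L(0)$. By the monotonicity of $\omega$, multiplication by $\zeta,w_1,\ldots,w_m$ induces commuting contractions
  $Z,W_1,\ldots,W_m$ on $\cH$. The difference $t_l(a) - t_l(a+1)$ equals $1/D_l$ for $a<D_l$ and $0$ otherwise, so
  \begin{equation}
    \label{eqn:defect_formula}
    \|x\|^2 - \|Zx\|^2 = \sum_{l=1}^L \frac{1}{D_l} \sum_{a < D_l} \sum_{k} q_l(k) \, |\widehat x(a,k)|^2.
  \end{equation}

  Next, consider the functional
  \begin{equation*}
    \psi(x) = \sum_{l=1}^L \frac{c_l}{D_l} \, \widehat x(D_l - 1, M_l).
  \end{equation*}
  Let $y^\#$ be the polynomial obtained from $y$ by conjugating its coefficients. By (ii), $|\psi(x y^\#)|$ is at most
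  \begin{equation*}
    \sum_{l=1}^L \frac{1}{D_l} \sum_{a<D_l} \sum_{k \le M_l}
    q_l(k)^{1/2} |\widehat x(a,k)| \cdot q_l(M_l-k)^{1/2} |\widehat y(D_l-1-a,M_l-k)|.
  \end{equation*}
  The Cauchy--Schwarz inequality and \eqref{eqn:defect_formula} now yield
  \begin{equation*}
    |\psi(x y^\#)|^2 \le (\|x\|^2 - \|Zx\|^2)(\|y\|^2 - \|Zy\|^2).
  \end{equation*}
  In particular, $\langle Xx,y \rangle = \psi(x y^\#)$ defines an operator $X$ on $\cH$, and $X$ satisfies \eqref{eqn:defect}.
  Moreover,
  \begin{equation*}
    \langle XZx,y \rangle = \psi(\zeta x y^\#) = \langle Xx,Zy \rangle,
  \end{equation*}
  so $XZ = Z^*X$. In the same way, $XW_i = W_i^*X$.

  Let $T$ be the tuple given by Lemma \ref{lem:block}. Then
  \begin{equation*}
    \sum_{l=1}^L c_l \, \phi_{D_l,M_l}(p) = \psi(\delta p) = \langle X \, (\delta p)(Z,W) 1, 1 \rangle,
  \end{equation*}
  and the last expression has modulus at most $\|p(T)\| \, \|1\|^2$.
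\end{proof}

For the rest of this section, $d=3$ and $m=1$.

\begin{lem}
  \label{lem:sqrt}
  Let $D_1 \ge \cdots \ge D_L \ge 1$ be integers and let $M_l = 2^l - 1$. There is a triple $T$ of commuting contractive
  matrices such that
  \begin{equation*}
    \Big| \sum_{l=1}^L \phi_{D_l,M_l}(p) \Big| \le 2 \sqrt{L} \, \|p(T)\|
  \end{equation*}
  for all polynomials $p$.
\end{lem}

\begin{proof}
  Let $I_1 = \{0,1\}$ and $I_l = \{2^{l-1},\ldots,2^l-1\}$ for $l \ge 2$. Writing $\chi$ for indicator functions, put
  \begin{equation*}
    q_l = \chi_{I_l} + \frac{1}{L} \chi_{[0,M_l]}.
  \end{equation*}
  Then $Q_j = \chi_{[0,M_j]} + L^{-1} \sum_{l \le j} \chi_{[0,M_l]}$ is non-increasing, and $Q_L(0) = 2$.
  If $0 \le k \le M_l$, then the larger of $k$ and $M_l - k$ belongs to $I_l$, so
  $q_l(k) q_l(M_l-k) \ge 1/L$. Apply Proposition \ref{prop:matrices} with $c_l = L^{-1/2}$.
\end{proof}

It remains to examine the polynomials in Theorem \ref{thm:main}. For $N \ge 1$, let
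\begin{equation*}
  F_N(z_1,z_2) = \frac{(z_1^N - z_2^N)^2}{N(z_1-z_2)}
  = \frac{z_1 - z_2}{N} \Big( \sum_{i=0}^{N-1} z_1^i z_2^{N-1-i} \Big)^2.
\end{equation*}
This polynomial is homogeneous of degree $2N-1$ and vanishes on the diagonal.

\begin{lem}
  \label{lem:FN}
  We have $\delta F_N = 2N \zeta^{2N-2}$, and $\sum_{j=0}^\infty |F_{2^j}| \le 8$ on $\bT^2$.
\end{lem}

\begin{proof}
  The formula for $\delta F_N$ follows from the second expression for $F_N$. Let $(z_1,z_2) \in \bT^2$ and
  $t = |z_1 - z_2|$. We may assume that $t>0$. Since $|z_1^N - z_2^N| \le \min(Nt,2)$,
  \begin{equation*}
    |F_N(z_1,z_2)| \le \min \Big( Nt, \frac{4}{Nt} \Big).
  \end{equation*}
  As $N$ runs through the powers of $2$, the terms with $Nt \le 2$ and those with $Nt>2$ are each dominated by a
  geometric series with sum $4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Let $M_l = 2^l-1$, so that $f_L = \sum_{l} F_{N_l} z_3^{M_l}$. By Lemma \ref{lem:FN} and the maximum principle,
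  $\|f_L\|_\infty \le 8$. Let $D_l = 2N_l - 1$. The $M_l$ are distinct, so
  \begin{equation*}
    \phi_{D_l,M_l}(f_L) = \frac{2N_l}{2N_l-1} \ge 1
  \end{equation*}
  for each $l$. The triple $T$ of Lemma \ref{lem:sqrt} therefore satisfies $L \le 2\sqrt{L} \, \|f_L(T)\|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
  For (a), let $T$ be the direct sum over $L$ of the triples in Theorem \ref{thm:main}.
  The maps $f \mapsto f(rT)$, $0 \le r<1$, are bounded on $A(\bD^3)$, but by (a) they are not uniformly bounded.
  Hence (b) follows from the uniform boundedness principle. For (c), note that
  $p(z) = z_4^{2^L} f_L(z_1/z_4,z_2/z_4,z_3/z_4)$ is a homogeneous polynomial with
  $\|p\|_\infty = \|f_L\|_\infty$ and $p(T,I) = f_L(T)$.
\end{proof}

\section{The best constant}
\label{sec:exact}

We now prove Theorem \ref{thm:exact}. Throughout this section, $d=m+2$ and
\begin{equation*}
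  R = \{ M \in \bN^m : M_i \le n_{i+2} \text{ for } 1 \le i \le m \}, \qquad G = G_{n_3} \cdots G_{n_d}.
\end{equation*}
The polynomials in the theorem are those of the form $p = \sum_{M \in R} p_M(z_1,z_2) w^M$.
The upper bound follows from the factorization argument of \cite{Hartz25}, applied to Landau's kernel.

\begin{lem}
  \label{lem:upper}
  If $p = \sum_{M \in R} p_M(z_1,z_2) w^M$, then $\|p\|_{\SA} \le G \|p\|_\infty$.
\end{lem}

\begin{proof}
  Let $g(w) = \sum_{M \in R} u_{M_1} \cdots u_{M_m} w^M$. Then $\sum_M |\widehat g(M)|^2 = G$, and by
  \eqref{eqn:convolution}, the coefficient of $w^M$ in $g^2$ is $1$ for every $M \in R$.
  Let $T$ be a tuple of commuting contractions. For $\eta \in \bT^m$, put
  $B(\eta) = g(\ol{\eta_1} T_3,\ldots,\ol{\eta_m} T_d)$. Comparing Fourier coefficients, we find that
  \begin{equation*}
    p(T) = \int_{\bT^m} B(\eta) \, p(T_1,T_2,\eta) \, B(\eta) \, d\sigma(\eta).
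  \end{equation*}
  By Theorem \ref{thm:ando}, the middle factor has norm at most $\|p\|_\infty$. By Parseval's identity,
  \begin{equation*}
    \int_{\bT^m} \|B(\eta) x\|^2 \, d\sigma(\eta)
    = \sum_{M \in R} |\widehat g(M)|^2 \, \|T_3^{M_1} \cdots T_d^{M_m} x\|^2 \le G \|x\|^2,
  \end{equation*}
  and the same bound holds for $B(\eta)^*$. The Cauchy--Schwarz inequality gives
  $|\langle p(T) x,y \rangle| \le G \|p\|_\infty \|x\| \, \|y\|$.
\end{proof}

For the lower bound, we must avoid the constant factors lost in Lemmas \ref{lem:sqrt} and \ref{lem:FN}.
We start with the polynomials, whose degrees may now be as large as we like.

\begin{lem}
  \label{lem:sharp_polynomials}
  Let $L \ge 1$ and $\varepsilon > 0$. There are homogeneous polynomials $P_1,\ldots,P_L$ in $z_1,z_2$, of degrees
  $D_1 > \cdots > D_L \ge 1$, such that
  \begin{enumerate}[label=\normalfont{(\alph*)}]
    \item $\sum_{l} |P_l| \le 1 + \varepsilon$ on $\bT^2$, and
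    \item $\delta P_l = b D_l \zeta^{D_l-1}$ for all $l$, where $b \ge 1 - \varepsilon$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Fix an integer $s \ge 1$ with $b = s/(s+1) \ge 1-\varepsilon$. Each $P_l$ will be of the form
  \begin{equation*}
    P = \frac{z_1^{st} - z_2^{st}}{2} \Big( \frac{z_1+z_2}{2} \Big)^t
  \end{equation*}
  for an integer $t \ge 1$. This polynomial has degree $D = (s+1)t$ and satisfies $\delta P = st \, \zeta^{D-1}$, which gives (b).
  On $\bT^2$, it is bounded by $1$ and vanishes on the diagonal. As $t \to \infty$, it tends to $0$ uniformly outside
  every neighborhood of the diagonal.

  We choose $P_L,P_{L-1},\ldots,P_1$ in this order. Suppose that $S = \sum_{j>l} |P_j|$ is at most
  $1 + (L-l)\varepsilon/L$. Since $S$ vanishes on the diagonal, $S < \varepsilon/L$ on a neighborhood $U$ of the diagonal.
  Take $t$ so large that $|P_l| < \varepsilon/L$ outside $U$ and that $D_l$ exceeds the degrees already chosen.
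  Then $S + |P_l| \le 1 + (L-l+1)\varepsilon/L$ on $\bT^2$. This proves (a).
\end{proof}

The optimal weights come from the Schur test for the Hankel matrix $(\kappa_{a+b})$. Given $n \in \bN$,
let $\kappa_0,\ldots,\kappa_n$ be as in Lemma \ref{lem:landau}. For $0 \le N \le n$, define
\begin{equation*}
  \theta_N(k) = \kappa_N \frac{u_{N-k}}{u_k} \quad (0 \le k \le N), \qquad \theta_N(k) = 0 \quad (k>N).
\end{equation*}

\begin{lem}
  \label{lem:weights}
  We have $\theta_N(k) \theta_N(N-k) = \kappa_N^2$ for $0 \le k \le N$. For $0 \le j \le n$, the function
  $\Theta_j = \theta_0 + \cdots + \theta_j$ is non-increasing on $\bN$, and $\Theta_n(0) = 1$.
\end{lem}

\begin{proof}
  The first statement is clear. If $k>j$, then $\Theta_j(k) = 0$. If $k \le j$, then Lemma \ref{lem:landau} shows that
  \begin{equation*}
    0 \le \Theta_j(k) = 1 - \sum_{N=j+1}^n \kappa_N \frac{u_{N-k}}{u_k}.
  \end{equation*}
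  Each quotient $u_{N-k}/u_k$ increases with $k$, because $(u_k)$ is decreasing. Thus $\Theta_j$ is non-increasing.
  Taking $j=n$ gives $\Theta_n(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
  In view of Lemma \ref{lem:upper}, it remains to show that $C \ge G$.
  List the elements of $R$ in lexicographic order as $M_1,\ldots,M_L$, and let $M_{l,i}$ be the $i$-th coordinate of $M_l$.
  Write $\kappa^{(i)},\theta^{(i)},\Theta^{(i)}$ for the objects above with $n = n_{i+2}$, and put
  \begin{equation*}
    c_l = \prod_{i=1}^m \kappa^{(i)}_{M_{l,i}}, \qquad q_l(k) = \prod_{i=1}^m \theta^{(i)}_{M_{l,i}}(k_i).
  \end{equation*}
  By Lemmas \ref{lem:landau} and \ref{lem:weights}, we have $\sum_l c_l = G$ and $Q_L(0) = 1$, and condition (ii) of
  Proposition \ref{prop:matrices} holds.

  To check condition (i), fix $j$ and a coordinate $i$. If $M$ belongs to $\{M_1,\ldots,M_j\}$, then so does
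  every element of $\bN^m$ below $M$. Group the elements of this set according to their coordinates other than the $i$-th.
  In each group, the $i$-th coordinate runs through an interval $\{0,\ldots,j'\}$. Hence $Q_j(k)$ is a linear combination of
  the functions $\Theta^{(i)}_{j'}(k_i)$, with non-negative coefficients that do not depend on $k_i$.
  By Lemma \ref{lem:weights}, it is non-increasing in $k_i$.

  Let $0<\varepsilon<1$, let $P_l$ and $D_l$ be as in Lemma \ref{lem:sharp_polynomials}, and set
  $p = \sum_l P_l(z_1,z_2) w^{M_l}$. Then $\|p\|_\infty \le 1+\varepsilon$ and
  $\phi_{D_l,M_l}(p) \ge 1 - \varepsilon$ for all $l$. Proposition \ref{prop:matrices} yields
  \begin{equation*}
    \|p\|_{\SA} \ge \sum_{l=1}^L c_l \, \phi_{D_l,M_l}(p) \ge (1-\varepsilon) G
    \ge \frac{1-\varepsilon}{1+\varepsilon} \, G \, \|p\|_\infty.
  \end{equation*}
  Letting $\varepsilon \to 0$ completes the proof.
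\end{proof}

\section{Henkin measures}
\label{sec:henkin}

It suffices to prove Theorem \ref{thm:henkin} for $d=3$. Indeed, let $\mu$ be a measure on $\bT^3$ with the stated properties,
and consider $\mu \times \sigma$ on $\bT^3 \times \bT^{d-3}$. We have $\int p \, d(\mu \times \sigma) = \int p(z,0) \, d\mu(z)$
and $\|p(\cdot,0)\|_{\SA} \le \|p\|_{\SA}$, so $\mu \times \sigma$ is $\SA$-Henkin. Polynomials in the first three variables show that
it is not Henkin. Its support is totally null, since the projection of a representing measure to $\bT^3$ is a representing measure.

So let $d=3$. Our measure will be a restriction of a generalized Riesz product. (For Riesz products in connection with Henkin measures on the
sphere, see \cite{Doubtsov98}.) The factors are supplied by the following lemma.

\begin{lem}
  \label{lem:factor}
  For each $\varepsilon>0$, there are a trigonometric polynomial $\rho \ge 0$ on $\bT^3$ with $\int \rho \, d\sigma = 1$
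  and a polynomial $g$, divisible by $z_1z_2z_3$, such that
  \begin{enumerate}[label=\normalfont{(\alph*)}]
    \item $\|g\|_\infty \le 1$ and $\int g \rho \, d\sigma \ge 1/48$, and
    \item $\big| \int p \rho \, d\sigma - p(0) \big| \le \varepsilon \|p\|_{\SA}$ for all polynomials $p$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Choose $L$ with $1/(2\sqrt L) \le \varepsilon$. Let $N_l = 2^{L-l}$, $D_l = 2N_l+1$ and $M_l = 2^l-1$. Let
  $K_D(\zeta) = \sum_{|j| \le D} (1 - |j|/D) \zeta^j \ge 0$ be the Fej\'er kernel, and define
  \begin{equation*}
    \rho(z) = \frac{1}{L} \sum_{l=1}^L K_{D_l}(z_1 \ol{z_2})
    \Big( 1 + \frac{1}{2} \Re \big[ (z_1^{D_l} - z_2^{D_l}) z_3^{M_l} \big] \Big) \ge 0.
  \end{equation*}
  For $D,M \ge 1$ and every polynomial $p$, we have
  \begin{align*}
    \int p \, K_D(z_1 \ol{z_2}) \, d\sigma &= p(0), \\
    \int p \, K_D(z_1 \ol{z_2}) (z_1^D - z_2^D) z_3^M \, d\sigma &= 0, \\
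    \int p \, K_D(z_1 \ol{z_2}) \ol{(z_1^D - z_2^D) z_3^M} \, d\sigma &= \phi_{D,M}(p).
  \end{align*}
  It is enough to check these for $p = z_1^i z_2^j z_3^k$. The first two are immediate. The third integral vanishes unless $i+j=D$ and $k=M$,
  and then it equals $(1-j/D) - (1-i/D) = (i-j)/D$. Consequently,
  \begin{equation*}
    \int p \rho \, d\sigma = p(0) + \frac{1}{4L} \sum_{l=1}^L \phi_{D_l,M_l}(p).
  \end{equation*}
  Thus $\int \rho \, d\sigma = 1$, and (b) follows from Lemma \ref{lem:sqrt}.

  Let $g = z_1 z_2 f_L/8$. Then $\|g\|_\infty \le 1$. Since $f_L$ vanishes when $z_1=z_2$, we have
  $\delta g = \zeta^2 \delta f_L/8$, so Lemma \ref{lem:FN} gives
  \begin{equation*}
    \phi_{D_l,M_l}(g) = \frac{2N_l}{8(2N_l+1)} \ge \frac{1}{12}.
  \end{equation*}
  This proves (a).
\end{proof}

For a trigonometric polynomial $V = \sum_\beta \widehat V(\beta) z^\beta$, let $\|V\|_W = \sum_\beta |\widehat V(\beta)|$, and let
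$\deg V$ be the largest $|\beta_i|$ with $\widehat V(\beta) \ne 0$. We write $z^n = (z_1^n,z_2^n,z_3^n)$ for $n \in \bN$.
If $U$ is another trigonometric polynomial, then
\begin{equation}
  \label{eqn:independence}
  \int V(z) U(z^n) \, d\sigma = \int V \, d\sigma \int U \, d\sigma \quad \text{ whenever } \deg V < n.
\end{equation}

Set $V_0 = 1$. Given $V_{k-1}$, apply Lemma \ref{lem:factor} with $\varepsilon = 2^{-k}/\|V_{k-1}\|_W$ to obtain
$\rho_k$ and $g_k$. Choose an integer
\begin{equation*}
  \nu_k > k + \sum_{j<k} \nu_j (\deg \rho_j + \deg g_j),
\end{equation*}
and put
\begin{equation*}
  V_k(z) = V_{k-1}(z) \rho_k(z^{\nu_k}), \qquad h_k(z) = g_k(z^{\nu_k}).
\end{equation*}
By \eqref{eqn:independence}, each $V_k \, d\sigma$ is a probability measure, and for each $\beta \in \bZ^3$, the sequence
$\int z^\beta V_k \, d\sigma$ is eventually constant. Hence these measures converge weak-$*$ to a probability measure $\mu_0$.

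\begin{lem}
  \label{lem:SA_henkin}
  Every measure that is absolutely continuous with respect to $\mu_0$ is $\SA$-Henkin.
\end{lem}

\begin{proof}
  Let $p$ be a polynomial. Suppose that $\gamma \in \bZ^3$ satisfies $|\gamma_i| < \nu_k$ for all $i$, and let
  $q(z) = \sum_{\alpha \in \bN^3} \widehat p(\nu_k \alpha - \gamma) z^\alpha$. Note that $\widehat p(\nu_k \alpha - \gamma) = 0$ if
  $\alpha \in \bZ^3$ has a negative entry. Therefore
  \begin{equation*}
    \int p(z) z^\gamma \big( \rho_k(z^{\nu_k}) - 1 \big) \, d\sigma = \int q \rho_k \, d\sigma - q(0).
  \end{equation*}
  By Lemmas \ref{lem:factor} and \ref{lem:roots}, this has modulus at most $2^{-k} \|p\|_{\SA}/\|V_{k-1}\|_W$.

  Now fix $\beta \in \bZ^3$. If $k \ge \max_i |\beta_i|$, then $\deg(z^\beta V_{k-1}) < \nu_k$. Expanding $z^\beta V_{k-1}$ in monomials,
  we obtain
  \begin{equation*}
    \Big| \int p z^\beta (V_k - V_{k-1}) \, d\sigma \Big| \le 2^{-k} \|p\|_{\SA}.
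  \end{equation*}
  Summing these estimates shows that for all $k \ge \max_i |\beta_i|$,
  \begin{equation*}
    \Big| \int p z^\beta \, d\mu_0 - \int p z^\beta V_k \, d\sigma \Big| \le 2^{-k} \|p\|_{\SA}.
  \end{equation*}
  Let $(p_j)$ be bounded in the Schur--Agler norm and tend to $0$ pointwise on $\bD^3$. By Montel's theorem, each Taylor coefficient of $p_j$ tends
  to $0$, so $\int p_j z^\beta V_k \, d\sigma \to 0$ for each fixed $k$. It follows that $z^\beta \, d\mu_0$ is $\SA$-Henkin.

  Since $\|p\|_\infty \le \|p\|_{\SA}$, the $\SA$-Henkin measures form a subspace that is closed in the total variation norm.
  The lemma now follows from the density of the trigonometric polynomials in $L^1(\mu_0)$.
\end{proof}

Consider the averages $A_j = j^{-2} \sum_{k=1}^{j^2} h_k$ and the Borel set
\begin{equation*}
  E = \Big\{ z \in \bT^3 : \liminf_{j \to \infty} \Re A_j(z) \ge \frac{1}{48} \Big\}.
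\end{equation*}

\begin{lem}
  \label{lem:null}
  The set $E$ is totally null, and $\mu_0(E) = 1$.
\end{lem}

\begin{proof}
  Let $\tau$ be a representing measure and let $i<k$. Since $g_k$ is divisible by $z_1z_2z_3$, all exponents in $h_k$ are at least
  $\nu_k > \deg h_i$. So $h_k \ol{h_i}$ agrees on $\bT^3$ with a polynomial that vanishes at the origin, and the $h_k$ are
  orthogonal in $L^2(\tau)$. Hence $\int |A_j|^2 \, d\tau \le j^{-2}$. These bounds are summable, so $A_j \to 0$ almost everywhere with
  respect to $\tau$, and $\tau(E)=0$.

  Let $a_k = \int g_k \rho_k \, d\sigma \ge 1/48$. Applying \eqref{eqn:independence} repeatedly and passing to the limit, we see that
  \begin{equation*}
    \int h_k \, d\mu_0 = a_k \quad \text{ and } \quad \int h_k \ol{h_i} \, d\mu_0 = a_k a_i \quad (i \ne k).
  \end{equation*}
  Thus the functions $h_k - a_k$ are orthogonal in $L^2(\mu_0)$ and have norm at most $1$. As before,
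  $A_j - j^{-2} \sum_{k \le j^2} a_k \to 0$ almost everywhere with respect to $\mu_0$. Therefore $\mu_0(E) = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:henkin}]
  Choose a compact subset of $E$ of positive $\mu_0$-measure, and let $\mu$ be the normalized restriction of $\mu_0$ to it.
  By Lemmas \ref{lem:SA_henkin} and \ref{lem:null}, $\mu$ is $\SA$-Henkin and has totally null support.
  The polynomials $A_j$ are bounded by $1$. They tend to $0$ pointwise on $\bD^3$, because
  $|h_k(z)| \le \max_i |z_i|^{\nu_k}$ by the Schwarz lemma. However, Fatou's lemma gives
  $\liminf_j \Re \int A_j \, d\mu \ge 1/48$. So $\mu$ is not Henkin.
\end{proof}

Theorem \ref{thm:exact} settles the dependence of the constant on the degree in one of three variables. For the total degree,
Theorems \ref{thm:main} and \ref{thm:exact} leave a gap: the best constant for polynomials of degree at most $n \ge 2$ lies between
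$\frac{1}{16} \lfloor \log_2 n \rfloor^{1/2}$ and $G_n$.

\begin{prob}
  Determine the order of growth of the best constant in von Neumann's inequality for three commuting contractions and
  polynomials of total degree at most $n$.
\end{prob}

\end{document}
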